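\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{claim}{Claim}
\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\bchi}{\boldsymbol{\chi}}
\newcommand{\bpsi}{\boldsymbol{\psi}}

\title{Infinitely Many Amicable Tuples}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that for every $k\ge5$ there are infinitely many amicable $k$-tuples, that is, sets of $k$ distinct positive integers with $\sigma(n_1)=\dots=\sigma(n_k)=n_1+\dots+n_k$, and that at least $X^{0.7k-1}$ of them lie in $[1,X]$ when $X$ is large.
\end{abstract}

\section{Introduction}

Two distinct positive integers are amicable if each is the sum of the proper divisors of the other. The pair $220,284$ was known in antiquity, and whether there are infinitely many such pairs is among the oldest open questions in number theory. The known theorems say that they are rare. Erd\H{o}s~\cite{E55} showed that amicable numbers have density zero, and Pomerance~\cite{P15} that at most $X/\exp(\sqrt{\log X})$ of them are below $X$ for large $X$.

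This paper concerns an extension of the notion which goes back to Dickson~\cite{D13} in 1913 and Mason~\cite{M21} in 1921. Writing $\sigma$ for the sum-of-divisors function, an \emph{amicable $k$-tuple} is a set of $k$ distinct positive integers with
\[
\sigma(n_1)=\dots=\sigma(n_k)=n_1+\dots+n_k.
\]
An example is $\{1980,2016,2556\}$. Further examples have been found by search, and Suzuki~\cite{S18} bounded the size of certain amicable tuples in terms of their number of prime factors. However, to our knowledge, there was no $k$ for which infinitely many amicable $k$-tuples were known to exist. We settle the question for all $k\ge5$.

\begin{theorem}\label{thm:main}
For every $k\ge5$, there are infinitely many amicable $k$-tuples. Moreover, if $X$ is sufficiently large in terms of $k$, then at least $X^{0.7k-1}$ of them are contained in $[1,X]$.
\end{theorem}

Since $k-1$ members of a tuple determine the last, the exponent cannot exceed $k-1$. The cases $k=2,3,4$ remain open.

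An amicable tuple is a representation $1=\sum_i n_i/\sigma(n_i)$ in which all the denominators agree. Our approach has parallels with the work of Conlon, Fox, He, Mubayi, Pham, Suk and Verstra\"ete~\cite{C25} on representing $1$ by unit fractions. They use a biased product measure to produce many inexact solutions with smooth denominators. They then make these exact with a reservoir, which removes the unwanted primes from the denominator and absorbs the remaining difference. Long progressions in sumsets are what make this possible.

Our proof also has two stages. First, a biased random product of primes gives a well-spread distribution on a fibre $\sigma^{-1}(L)$, and we show that the $k$-fold sumset of this fibre contains long arithmetic progressions. As we have only boundedly many summands, the structure theorem for subset sums used in~\cite{C25} is not available, and we use the circle method in its place. Second, we move the target into one of these progressions. A reservoir of further primes removes the congruence obstructions at all but five primes. A factor common to all the $n_i$ then absorbs those five, together with the error in size.

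Several ingredients have earlier sources. Building large fibres from primes with smooth shifts is an idea of Erd\H{o}s~\cite{E35}, who also suggested looking for amicable pairs inside large fibres (see te Riele~\cite{R94}). Spread distributions are familiar from work on sunflowers~\cite{ALWZ}. The circle method was applied to very smooth numbers by Lagarias and Soundararajan~\cite{LS12} and by Harper~\cite{H16}, and our pairing of a bilinear bound with a mean value estimate follows theirs. The sieve argument in Section~\ref{sec:res} is in the spirit of Elliott's work~\cite{El95} on the group generated by shifted primes.

\section{Building fibres through entropy}\label{sec:ent}

In this section, we construct the random integers from which our tuples are made. Throughout the paper,
\[
\theta=0.702,\qquad \gamma=0.44,\qquad \eps=1/2000,
\]
and $p,\ell,r$ denote primes. An integer is \emph{$y$-smooth} if it has no prime factor larger than $y$. If $B$ is a set of primes, the \emph{$B$-part} of an integer is its largest divisor composed of primes in $B$.

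A \emph{block} is a random squarefree positive integer $a$ for which $\sigma(a)$ is constant. It is \emph{$\xi$-spread}, where $0<\xi<1$, if $\Pr(d\mid a)\le d^{-\xi}$ for all $d\ge1$. A product of independent $\xi$-spread blocks which use disjoint sets of primes is again a $\xi$-spread block. If $a$ is $\xi$-spread and always at least $\sigma(a)/2$, then
\begin{equation}\label{eq:atom}
\max_m\Pr(a=m)\le2\sigma(a)^{-\xi}.
\end{equation}

\begin{lemma}\label{lem:blocks}
Let $B$ be a finite set of primes. There are independent $\theta$-spread blocks $b_1,b_2,\dots$, using pairwise disjoint sets of primes $\cP_1,\cP_2,\dots$, such that the following hold, where $\cP=\bigcup_j\cP_j$, $a_s=b_1\cdots b_s$ and $M_s=\sigma(a_s)$, with $a_0=M_0=1$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item $\cP$ is disjoint from $B$, has $O(z^{1-\eps})$ elements up to $z$ and satisfies $\sum_{p\in\cP}1/p\le1/200$.
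\item $M_s\to\infty$ and $M_{s+1}\ll_\eta M_s^{1+\eta}$ for every $\eta>0$.
\item The $B$-part of $M_s$ is at most $M_s^{1/1000}$.
\end{enumerate}
\end{lemma}

By (i), every product $a$ of distinct blocks $b_j$ satisfies $0.995\,\sigma(a)\le a\le\sigma(a)$.

Each block comes from conditioning a product measure on the most likely value of $\sigma$. When the numbers $p+1$ are smooth, $\sigma$ has so little entropy that this costs almost nothing.

\begin{lemma}\label{lem:mode}
Let $z$ be large, $y\ge2$ and $0<\xi<1$. Let $\cQ$ be a set of primes $p\in(z^{0.9},z]$ with $p+1$ $y$-smooth. Put $\rho=z^{-\xi}$ and $h=\rho|\cQ|$, and suppose that $h\ge y\log^2z$. Form a product $a$ by including each $p\in\cQ$ independently with probability $\rho/(1+\rho)$, and let $W$ be a most likely value of $\sigma(a)$. Then
\[
\Pr(\sigma(a)=W)\ge z^{-2y},\qquad \tfrac15h\log z\le\log W\le h\log(z+1),
\]
and $a$ conditioned on $\sigma(a)=W$ is a $\xi$-spread block.
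\end{lemma}

\begin{proof}
At most $y$ primes can divide $\sigma(a)$, and the exponent of each takes at most $z^2$ values. This gives the first bound.

Write $\omega(m)$ for the number of prime factors of $m$, so that $\Pr(a=m)$ is proportional to $\rho^{\omega(m)}$. If $d$ is a product of distinct primes from $\cQ$, then considering the injection $m\mapsto m/d$ gives
\[
\Pr(d\mid a,\ \sigma(a)=W)\le\rho^{\omega(d)}\Pr\big(\sigma(a)=W/\sigma(d)\big)\le\rho^{\omega(d)}\Pr(\sigma(a)=W).
\]
Since $\rho^{\omega(d)}\le d^{-\xi}$, the conditioned variable is $\xi$-spread. Taking $d$ prime, we also see that the conditional mean of $\omega(a)$ is at most $h$, so $W\le(z+1)^h$.

Finally, the unconditioned mean of $\omega(a)$ is at least $h/2$. By Chernoff's bound, $\Pr(\omega(a)\le h/4)\le e^{-h/16}<z^{-2y}$. Hence some value of $a$ with $\sigma(a)=W$ has more than $h/4$ prime factors, and $W\ge z^{0.9h/4}$.
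\end{proof}

The primes are supplied by the case of shift $+1$ in a theorem of Baker and Harman~\cite[Theorem 1]{BH98}. Lichtman~\cite{L22} has since lowered the exponent, but any exponent below $0.3$ would serve.

\begin{theorem}\label{thm:BH}
There is a constant $C$ such that, for all large $z$, at least $z/(\log z)^C$ primes $p\le z$ have $p+1$ $z^{0.2961}$-smooth.
\end{theorem}

\begin{proof}[Proof of Lemma~\ref{lem:blocks}]
Let $z_j=\exp\sqrt{j+j_0}$, where $j_0$ is large. We choose the sets $\cP_j$ in order. From the primes given by Theorem~\ref{thm:BH} for $z=z_j$, discard those which are at most $z_j^{1-\eps}$, those which lie in an earlier set, and those for which the $B$-part of $p+1$ exceeds $z_j^\eps$. Let $\cP_j$ consist of $\lfloor z_j^{1-2\eps}\rfloor$ of the remaining primes. This is possible because the three conditions remove at most $z_j^{1-\eps}$, $z_j^{1-2\eps}\log^2z_j$ and $O_B(z_j^{1-\eps/2})$ primes, respectively.

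Apply Lemma~\ref{lem:mode} to $\cP_j$ with $\xi=\theta$ and $y=z_j^{0.2961}$, noting that $h\asymp z_j^{1-2\eps-\theta}=z_j^{0.297}$. We obtain a $\theta$-spread block $b_j$ with $\log\sigma(b_j)\asymp z_j^{0.297}\log z_j$. As $z_{j+1}/z_j\to1$, it follows that $\log\sigma(b_{s+1})=o(\log M_s)$, which gives (ii).

Only the $O(\log^2z)$ sets $\cP_j$ with $z_j^{1-\eps}\le z$ contain primes up to $z$, and each has at most $z^{(1-2\eps)/(1-\eps)}$ elements. Moreover, $\sum_{p\in\cP}1/p\le\sum_jz_j^{-\eps}$. So (i) holds when $j_0$ is large. Lastly, (iii) holds because $z_j^\eps\le p^{1/1000}$ for all $p\in\cP_j$.
\end{proof}

\section{Sums of elements of a fibre}\label{sec:sums}

Fix blocks as in Lemma~\ref{lem:blocks}. Implied constants in this section may depend on them. The next result says that the distribution of a sum of five or more elements of our fibre is nearly constant along long progressions. It allows an extra block $w$, which will later be the reservoir, and it is essential that the bound does not depend on $w$.

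\begin{theorem}\label{thm:prog}
There is a constant $C_0$ with the following property. Let $w$ be a $\gamma$-spread block which is independent of the $b_j$, has no prime factor in $\cP$ and satisfies $w\ge0.995\,\sigma(w)$. Let $J$ satisfy $\sigma(w)\le\log M_J$, and put $L=\sigma(w)M_J$. For $k\ge5$, let $Y_1,\dots,Y_k$ be independent copies of $wa_J$ and set
\[
R(N)=\Pr(Y_1+\dots+Y_k=N).
\]
If $K$ is a positive integer, $N\equiv N'\pmod{K!}$ and $|N-N'|\le L/K^4$, then
\[
|R(N)-R(N')|\le C_0K^{-1/300}/L.
\]
\end{theorem}

Write $e(\alpha)=e^{2\pi i\alpha}$. We will use the large sieve inequality~\cite[Theorem 7.7]{IK}: if the points $\alpha_m$ are $\delta$-separated modulo $1$, then
\[
\sum_m\Big|\sum_{n\le V}c_ne(n\alpha_m)\Big|^2\le(V+\delta^{-1})\sum_{n\le V}|c_n|^2.
\]
Let $f_s(\alpha)=\E\,e(\alpha a_s)$. Parseval's identity and~\eqref{eq:atom} give
\begin{equation}\label{eq:parseval}
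\int_0^1|f_s(\alpha)|^2\,d\alpha\le2M_s^{-\theta}.
\end{equation}
We also need a pointwise bound.

\begin{lemma}\label{lem:bilinear}
Let $M=M_s$ and $\alpha=c/q+t/M$, where $\gcd(c,q)=1$ and $t$ is real. Put $H=q(1+|t|)$. Then, for every $\eta>0$,
\[
|f_s(\alpha)|^2\ll_\eta M^{-\theta+\eta}\max(H,M/H).
\]
\end{lemma}

\begin{proof}
Let $Z=\frac12\min(H,M/H)$, so that $M/Z=2\max(H,M/H)$. The bound is trivial if $Z\le1$. Otherwise, let $i$ be largest with $M_i<Z$, and put $U=M_i$ and $V=M/U$. Then $i<s$, and Lemma~\ref{lem:blocks}(ii) gives $M/Z\le V\ll_\eta M^{1+\eta}/Z$.

If $0<m<U$, then $|mt/M|\le1/(2q)$. When $q\nmid m$, the distance from $m\alpha$ to the nearest integer is therefore at least $1/(2q)\ge Z/M$. When $q\mid m$, we have $q<H/2$, so $|t|>1$ and $q|t|\ge H/2$. The distance is then $m|t|/M\ge H/(2M)\ge Z/M$. Thus the points $m\alpha$ with $1\le m\le U$ are $(1/V)$-separated.

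Now $a_s=a_ia'$, where $a_i\le U$ and $a'\le V$ are independent $\theta$-spread blocks. By Cauchy--Schwarz, \eqref{eq:atom} and the large sieve,
\[
|f_s(\alpha)|^2\le2U^{-\theta}\sum_{m\le U}\big|\E\,e(m\alpha a')\big|^2\ll U^{-\theta}\cdot V\cdot V^{-\theta}=M^{-\theta}V.\qedhere
\]
\end{proof}

Lemma~\ref{lem:bilinear} is strongest when $M$ is about $H^2$. To prove Theorem~\ref{thm:prog}, we therefore reveal the blocks from the last to the first until the part still hidden has about this size. The revealed part may share a factor with $q$, but spreadness makes this unlikely.

\begin{proof}[Proof of Theorem~\ref{thm:prog}]
Let $f(\alpha)=\E\,e(\alpha wa_J)$, so that $R(N)=\int_0^1f(\alpha)^ke(-N\alpha)\,d\alpha$. For $Q,T\ge1$, define
\[
I(Q,T)=\sum_{Q\le q<2Q}\ \sum_{\substack{c\bmod q\\\gcd(c,q)=1}}\ \int_{T\le1+|t|<2T}\Big|f\Big(\frac cq+\frac tL\Big)\Big|^5dt.
\]

\begin{claim}\label{cl:tail}
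If $QT\le2\sqrt L$, then $I(Q,T)\ll(QT)^{-1/200}$, uniformly in $w$ and $J$.
\end{claim}

Let us first see why this suffices. By Dirichlet's approximation theorem, every $\alpha$ can be written as $c/q+t/L$ with $\gcd(c,q)=1$ and $q(1+|t|)\le2\sqrt L$. Those $\alpha\in[0,1]$ which have a representation with $q(1+|t|)\le K$ form a set of measure at most $2K^2/L$. On this set, $|e(-N\alpha)-e(-N'\alpha)|\le2\pi K^{-3}$, so it contributes $O(1/(KL))$ to $R(N)-R(N')$. Since $|f|^k\le|f|^5$, the other $\alpha$ contribute at most $(2/L)\sum I(Q,T)$, summed over powers of two with $K/4<QT\le2\sqrt L$. By the claim, this is $O(K^{-1/300}/L)$.

We now prove the claim. Put $H=QT$ and fix a small absolute constant $\eta>0$. For $d<2Q$, let $s(d)$ be the largest $s\in[0,J]$ with $M_s\le(2H/d)^2$. Then
\begin{equation}\label{eq:scale}
H^{-\eta}(H/d)^2\ll M_{s(d)}\le4(H/d)^2.
\end{equation}
Indeed, if $s(d)<J$, the lower bound follows from Lemma~\ref{lem:blocks}(ii). If $s(d)=J$, it follows from $H^2\le4L\le4M_J\log M_J$ and $M_J\le4H^2$.

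Let $v_s=wb_{s+1}\cdots b_J$, which is a $\gamma$-spread block. Given $q\in[Q,2Q)$, put $d_s=\gcd(v_s,q)$, and let $S$ be the largest $s\in[0,J]$ with $M_s\le(2H/d_s)^2$. Such an $s$ exists, since $s=0$ qualifies. If $S<J$, then
\[
M_{S+1}>(2H/d_{S+1})^2\ge(2H/d_S)^2,
\]
so in every case $S=s(d_S)$. The events $\Omega_d=\{d_S=d\}$ with $d\mid q$ partition the probability space. The event $\Omega_d$ depends only on $w$ and the $b_j$ with $j>s(d)$, and it implies that $\gcd(v_{s(d)},q)=d$. In particular, $\Pr(\Omega_d)\le d^{-\gamma}$, and
\[
f(\alpha)=\sum_{d\mid q}\E\big[1_{\Omega_d}\,f_{s(d)}(v_{s(d)}\alpha)\big].
\]
As $q$ has $O(H^\eta)$ divisors, H\"older's inequality gives
\begin{equation}\label{eq:holder}
|f(\alpha)|^5\ll H^{4\eta}\sum_{d\mid q}d^{-4\gamma}\,\E\big[1_{\gcd(v_{s(d)},q)=d}\,|f_{s(d)}(v_{s(d)}\alpha)|^5\big].
\end{equation}

Fix $d$ and a value $v$ of $v_{s(d)}$ divisible by $d$. Write $s=s(d)$ and $M=M_s$, so that $L=\sigma(v)M$. If $\gcd(v,q)=d$ and $\alpha=c/q+t/L$, then
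\[
v\alpha\equiv\frac{c'}{q'}+\frac{t'}M\pmod1,\qquad q'=\frac qd,\quad c'\equiv\frac{cv}d\pmod{q'},\quad t'=\frac{v}{\sigma(v)}\,t.
\]
Here $\gcd(c',q')=1$, each pair $(q',c')$ arises from at most $d$ pairs $(q,c)$, and $1/2\le v/\sigma(v)\le1$. Thus $q'(1+|t'|)\asymp H/d$, and Lemma~\ref{lem:bilinear} and~\eqref{eq:scale} yield
\[
|f_s(v\alpha)|^2\ll H^{O(\eta)}(H/d)^{1-2\theta}.
\]
The fractions $c'/q'$ are $(d/2Q)^2$-separated and $|t'|\le2T$. By~\eqref{eq:scale}, the arcs $c'/q'+t'/M$ therefore cover each point of the circle $O(1+TQ^2/(d^2M))=O(H^\eta)$ times. We use the pointwise bound on three of the five factors and~\eqref{eq:parseval} on the other two. Summing over those $q$ with $\gcd(v,q)=d$, we get
\[
\sum_q\sum_c\int|f_s(v\alpha)|^5dt\ll dH^{O(\eta)}(H/d)^{\frac32(1-2\theta)}M^{1-\theta}\ll dH^{O(\eta)}(H/d)^{\frac72-5\theta}.
\]
Now $\frac72-5\theta=-0.01$, and $d\mid v_{s(d)}$ with probability at most $d^{-\gamma}$. Inserting these facts in~\eqref{eq:holder} gives
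\[
I(Q,T)\ll H^{-0.01+O(\eta)}\sum_{d\ge1}d^{1.01-5\gamma}.
\]
The series converges because $5\gamma=2.2$, and the claim follows when $\eta$ is small enough.
\end{proof}

\section{A reservoir of shifted primes}\label{sec:res}

Theorem~\ref{thm:BH} gives no control over the blocks $b_j$ modulo small integers. We now build a block which is equidistributed modulo any given integer that avoids five fixed primes.

\begin{theorem}\label{thm:res}
There is a set $B$ of at most five primes, including $2$, with the following property. Let $\cP$ be a set of primes with $O(z^{1-\eps})$ elements up to $z$, and let $D$ and $q$ be positive integers, where $q$ has no prime factor in $B$. Then there is a $\gamma$-spread block $w$ such that
\begin{enumerate}[label=\textup{(\roman*)}]
\item no prime factor of $w$ lies in $\cP$ or divides $D$;
\item $w\ge0.995\,\sigma(w)$ and $D\mid\sigma(w)$;
\item $\Pr(w\equiv c\bmod q)\ge1/(2\varphi(q))$ whenever $\gcd(c,q)=1$.
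\end{enumerate}
\end{theorem}

The proof uses two classical results. The first is the Bombieri--Vinogradov theorem~\cite[Theorem 17.1]{IK}: for every $A>0$,
\begin{equation}\label{eq:BV}
\sum_{d\le z^{0.49}}\ \max_{t\le z}\ \max_{\gcd(c,d)=1}\Big|\pi(t;d,c)-\frac{\operatorname{li}(t)}{\varphi(d)}\Big|\ll_A\frac z{(\log z)^A}.
\end{equation}
The second is Selberg's upper bound sieve for two linear forms~\cite[Theorem 5.7]{HR}.

\begin{lemma}\label{lem:selberg}
Let $F_i(t)=u_it+v_i$, for $i=1,2$, have integer coefficients of size $T^{O(1)}$, with $u_1u_2(u_1v_2-u_2v_1)\ne0$. Let $\nu(\ell)$ be the number of roots of $F_1F_2$ modulo $\ell$, and suppose that $\nu(\ell)<\ell$ for all $\ell$. Then the number of positive integers $t\le T$ for which $F_1(t)$ and $F_2(t)$ are both prime is at most
\[
(8+o(1))\,\frac T{\log^2T}\prod_\ell\Big(1-\frac{\nu(\ell)}\ell\Big)\Big(1-\frac1\ell\Big)^{-2}.
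\]
\end{lemma}

Let $\cQ(z)$ be the set of primes $p\in(z^{0.9},z]$ for which $p+1$ is $z^{0.55}$-smooth. For a Dirichlet character $\chi$, define
\[
\Delta_z(\chi)=1+\min_\psi\sum_{p\in\cQ(z)}|\chi(p)-\psi(p+1)|^2,
\]
where $\psi$ ranges over the completely multiplicative functions with values on the unit circle. There are only countably many characters, so we may fix a sequence $\cZ$ of values $z\to\infty$ along which $\log\Delta_z(\chi)/\log z$ converges for every $\chi$. Call $\chi$ \emph{exceptional} if the limit is less than $1$. Such a character may be nearly constant on fibres of $\sigma$. We cannot rule out non-principal exceptional characters, but we can confine them.

\begin{lemma}\label{lem:exceptional}
There is a set of at most four primes such that the modulus of every non-principal exceptional character is divisible by one of them.
\end{lemma}

\begin{proof}
Suppose not. Then we can successively choose non-principal exceptional characters $\chi_1,\dots,\chi_5$ and primes $\ell_1,\dots,\ell_5$ so that $\ell_i$ divides the conductor of $\chi_i$, but not the modulus of $\chi_j$ for any $j>i$. Let $q$ be the product of the five moduli. We will construct $32$ disjoint events, each of probability at least $1/28$.

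Choose a unit $c_i$ modulo $q$ which has $\chi_i(c_i)\ne1$ and is $1$ modulo the part of $q$ coprime to $\ell_i$. Then $\chi_j(c_i)=1$ for $j>i$. For $S\subseteq\{1,\dots,5\}$, put $c_S=\prod_{i\in S}c_i$, and write $\bchi=(\chi_1,\dots,\chi_5)$. The $32$ vectors $\bchi(-c_S)$ are distinct, since those for $S$ and $S'$ differ in the coordinate $\max(S\triangle S')$. Let $10\delta$ be the least distance between two of them in the maximum norm. Let $e_S\in[1,q]$ be $1$ modulo the $\{\ell_i:i\in S\}$-part of $q$ and $0$ modulo the rest of $q$, and put $n_0=1-c_1\cdots c_5$. By the Chinese remainder theorem,
\begin{equation}\label{eq:idem}
e_S^2\equiv e_S,\qquad e_Sn_0-1\equiv-c_S\pmod q.
\end{equation}

Take $z\in\cZ$ large, and let $\bpsi=(\psi_1,\dots,\psi_5)$ consist of minimizers for the $\Delta_z(\chi_i)$. Call a prime $p\le z$ \emph{typical} if $p\in\cQ(z)$ and $\|\bchi(p)-\bpsi(p+1)\|_\infty\le\delta$. Since the $\chi_i$ are exceptional, there is a fixed $\zeta>0$ such that all but at most $z^{1-\zeta}$ of the primes $p\le z$ with $p+1$ $z^{0.55}$-smooth are typical.

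By the pigeonhole principle, each $e_S$ has a positive power $u_S=O(1)$ with $\|\bpsi(u_S)-(1,\dots,1)\|_\infty\le\delta$. Similarly, there is a set $V$ of $\lceil\log^2z\rceil$ positive integers $v\le\log^3z$, all $1$ modulo $q$, whose vectors $\bpsi(v)$ are within $\delta$ of each other. Suppose that $n\equiv n_0\pmod q$, $m\in u_SV$ and $m'\in u_{S'}V$, and that $mn-1$ and $m'n-1$ are both typical primes. Then~\eqref{eq:idem} gives
\[
\|\bchi(-c_S)-\bchi(-c_{S'})\|_\infty\le2\delta+\|\bpsi(m)-\bpsi(m')\|_\infty\le5\delta,
\]
so $S=S'$.

We now choose $n$ at random. Let $q^*\le\log^2z$ be the product of $q$ and all the primes up to $\log\log z$ which do not divide $q$. Let $r\in[z^{0.45},2z^{0.45}]$ be a prime, to be specified. Define $n_r\in[0,q^*r)$ by $n_r\equiv n_0\pmod q$ and $n_r\equiv0\pmod{rq^*/q}$. Put $T=\lfloor z^{0.55}/\log^6z\rfloor$, and let $n=n_r+q^*rt$, where $t$ is uniform in $\{1,\dots,T\}$. For $m\in\bigcup_Su_SV$, let $E_m$ be the event that $mn-1$ is a typical prime. Set $\kappa=q^*/(\varphi(q^*)\log z)$.

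\begin{claim}\label{cl:moments}
For a suitable $r$, we have $\Pr(E_m)=(1+o(1))\kappa$ for all $m$ and $\Pr(E_m\cap E_{m'})\le27\kappa^2$ for all distinct $m,m'$.
\end{claim}

Given the claim, Cauchy--Schwarz and the fact that $\kappa|V|\to\infty$ show that
\[
\Pr\Big(\bigcup_{m\in u_SV}E_m\Big)\ge\frac{(1-o(1))\kappa^2|V|^2}{27\kappa^2|V|^2+2\kappa|V|}\ge\frac1{28}
\]
for each $S$. We saw above that these $32$ unions are disjoint, so we have a contradiction.

To prove the claim, note first that the primes larger than $\log\log z$ which divide a nonzero integer of size $(\log z)^{O(1)}$ have reciprocal sum $o(1)$. By~\eqref{eq:idem} and the choice of $n_r$, the number $mn-1$ runs over $T$ consecutive members of a reduced class modulo $mq^*r$. We also have $mn\le z$ and $mn/r\le z^{0.55}$, so $mn$ is $z^{0.55}$-smooth.

For each $m$, \eqref{eq:BV} shows that the error term for the modulus $mq^*r$ exceeds $T/\log^2z$ for only $O_A(z^{0.45}\log^{8-A}z)$ values of $r$. There are $O(\log^2z)$ values of $m$. Hence, for all but a proportion $o(1)$ of the primes $r$, and for every $m$, the probability that $mn-1$ is prime is
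\[
(1+o(1))\frac{mq^*r}{\varphi(mq^*r)\log z}=(1+o(1))\kappa.
\]
Each prime $p\le z$ is $-1$ modulo at most two of the possible $r$. So, again for all but a proportion $o(1)$ of the $r$, at most $z^{0.55-\zeta/2}=o(\kappa T)$ primes $p\le z$ with $r\mid p+1$ and $p+1$ $z^{0.55}$-smooth fail to be typical. Any $r$ with both properties gives the first estimate.

For the second, apply Lemma~\ref{lem:selberg} to $mn-1$ and $m'n-1$ as linear forms in $t$. Their determinant is $q^*r(m'-m)$. We have $\nu(\ell)=0$ for $\ell\mid q^*$ and $\nu(\ell)=2$ for $\ell\nmid q^*rmm'(m-m')$, while the remaining primes have reciprocal sum $o(1)$. The product in the lemma is therefore at most $(1+o(1))(q^*/\varphi(q^*))^2$. As $\log T\sim0.55\log z$ and $8/0.55^2<27$, the claim follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:res}]
Let $B$ consist of $2$ and the primes from Lemma~\ref{lem:exceptional}. Take $z\in\cZ$ large and put $\cQ=\cQ(z)\setminus\cP$.

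For $r\in[z^{0.45},2z^{0.45}]$, every prime $p\in(z^{0.9},z/2]$ with $Dr\mid p+1$ lies in $\cQ(z)$, and each $p$ arises from at most two $r$. Summing over $r$ with~\eqref{eq:BV}, we find that $\cQ$ contains $z^{1-o(1)}$ primes congruent to $-1$ modulo $D$. We may therefore apply Lemma~\ref{lem:mode} with $\xi=\gamma$, $y=z^{0.55}$ and $h=z^{0.56-o(1)}$. Let $a$ and $W$ be as in that lemma, so that
\begin{equation}\label{eq:modeprob}
\Pr(\sigma(a)=W)\ge\exp(-2z^{0.55}\log z),
\end{equation}
and let $w$ be the conditioned variable.

Property (i) is clear. The upper bound on $W$ shows that $w$ has at most $2h$ prime factors, so $w/W\ge1-2hz^{-0.9}=1-o(1)$. The probability that $a$ has no prime factor congruent to $-1$ modulo $D$ is at most $\exp(-z^{0.56-o(1)})$. Comparing with~\eqref{eq:modeprob} gives $D\mid W$, which proves (ii).

For (iii), let $\chi$ be a non-principal character modulo $q$. It is not exceptional, so $\Delta_z(\chi)=z^{1-o(1)}$, and deleting the primes of $\cP$ changes the sum defining $\Delta_z(\chi)$ by only $O(z^{1-\eps})$. Write $\rho'=\rho/(1+\rho)$. For every $\psi$,
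\begin{align*}
\big|\E\,\chi(a)\overline{\psi(\sigma(a))}\big|^2&=\prod_{p\in\cQ}\big(1-\rho'(1-\rho')|\chi(p)-\psi(p+1)|^2\big)\\
&\le\exp(-z^{0.56-o(1)}).
\end{align*}
If the values of $\psi$ at the primes are chosen independently and uniformly on the unit circle, then the mean of $\psi(W)\overline{\psi(m)}$ is $1_{m=W}$. Averaging over $\psi$ thus gives $|\E\,\chi(a)1_{\sigma(a)=W}|\le\exp(-z^{0.56-o(1)})$. By~\eqref{eq:modeprob}, $\E\,\chi(w)=o(1)$, and (iii) follows from the orthogonality of characters.
\end{proof}

\section{Absorption}

We can now prove the following more general form of Theorem~\ref{thm:main}, which is the case $x=1$.

\begin{theorem}\label{thm:general}
Let $k\ge5$ and let $x$ be a rational number with $0<x\le k/5$. For all sufficiently large $X$, there are at least $X^{0.7k-1}$ sets of $k$ distinct positive integers $n_1,\dots,n_k\le X$ such that
\[
\sigma(n_1)=\dots=\sigma(n_k)\qquad\text{and}\qquad\sum_{i=1}^k\frac{n_i}{\sigma(n_i)}=x.
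\]
\end{theorem}

Fix $k$ and $x$, the set $B$ from Theorem~\ref{thm:res}, and blocks as in Lemma~\ref{lem:blocks} for this $B$. Since $|B|\le5$,
\[
\lambda:=\prod_{\ell\in B}\frac\ell{\ell-1}\le\frac21\cdot\frac32\cdot\frac54\cdot\frac76\cdot\frac{11}{10}<4.9.
\]
Multiplying $k$ elements of $\sigma^{-1}(L)$ by a factor $g$ coprime to them all changes the sum that they must have from $xL$ to $xL\sigma(g)/g$. The next lemma uses this freedom to steer the target, both in size and modulo powers of the primes in $B$.

\begin{lemma}\label{lem:absorb}
Let $K$ be a positive integer and let $q$ be the largest divisor of $K!$ with no prime factor in $B$. There are positive integers $D$ and $C$ with the following property. Suppose that $L$ is a positive multiple of $D$ and that $N_0\in[0.99kL,kL]$ is a multiple of $q$. Then there is a positive integer $g$, at most $C$ times the $B$-part of $L$, whose prime factors all divide $D$ and lie outside $\cP$, such that $N=xL\sigma(g)/g$ is an integer with
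\[
N\equiv N_0\pmod{K!}\qquad\text{and}\qquad|N-N_0|\le L/K^4.
\]
\end{lemma}

\begin{proof}
Write $v_\ell$ for the $\ell$-adic valuation. We first set aside finitely many integers, chosen independently of $L$ and $N_0$.

The primes outside $\cP\cup B$ have divergent reciprocal sum. Hence the ratios $\sigma(g_1)/g_1$, for squarefree $g_1$ composed of such primes, are dense in $[1,\infty)$. As $x\lambda<0.99k$, there is a finite set $\cG$ of these integers such that every point of $[0.99k,k]$ is within $1/(2K^4)$ of $x\lambda\sigma(g_1)/g_1$ for some $g_1\in\cG$.

Let $E$ be a common multiple of the numbers $\varphi(\ell'(\ell-1))$ over all $\ell,\ell'\in B$. If $\ell\in B$ and $E\mid e$, then $\sigma(\ell^e)=1+\ell(\ell^e-1)/(\ell-1)$ is $1$ modulo every prime in $B$. In each reduced class modulo $\prod_{\ell\in B}\ell^{v_\ell(K!)+E}$, fix a large prime which lies outside $\cP$ and divides no element of $\cG$. This is possible by Lemma~\ref{lem:blocks}(i) and the prime number theorem for progressions. Let $D$ be the product of these primes, the elements of $\cG$, the denominator of $x$, $K!$ and a large power of $\prod_{\ell\in B}\ell$.

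Given $L$ and $N_0$, we take $g=g_1g_2r$, where the factors are chosen as follows.
\begin{enumerate}
\item Choose $g_1\in\cG$ with $|x\lambda\sigma(g_1)/g_1-N_0/L|\le1/(2K^4)$.
\item For $\ell\in B$, let $e_\ell$ be the least multiple of $E$ exceeding $v_\ell(xL\sigma(g_1))$, and put $g_2=\prod_{\ell\in B}\ell^{e_\ell}$. Then $N_1=xL\sigma(g_1g_2)/(g_1g_2)$ satisfies $-E\le v_\ell(N_1)\le-1$ for every $\ell\in B$.
\item It follows that $N_0/N_1-1$ is an $\ell$-adic unit for every $\ell\in B$. Let $r$ be the fixed prime which satisfies $r^{-1}\equiv N_0/N_1-1\pmod{\ell^{v_\ell(K!)+E}}$ for all $\ell\in B$.
\end{enumerate}
Then $N=N_1(1+1/r)$ has $v_\ell(N-N_0)\ge v_\ell(K!)$ for $\ell\in B$. For $\ell\notin B$, we have $v_\ell(N)\ge v_\ell(xL/(g_1r))\ge v_\ell(K!)$, and also $v_\ell(N_0)\ge v_\ell(K!)$. So $N$ is an integer congruent to $N_0$ modulo $K!$.

By taking the fixed primes and the power in $D$ large enough, we make $(1+1/r)\sigma(g_2)/g_2$ as close to $\lambda$ as we wish, uniformly in $L$ and $N_0$. This gives $|N-N_0|\le L/K^4$. The bound on $g$ holds because $g_1$, $r$ and the differences $e_\ell-v_\ell(L)$ are bounded.
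\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
Put $c_k=2^{-k-2}/k$ and choose $K$ with $C_0K^{-1/300}\le c_k/2$, where $C_0$ is the constant in Theorem~\ref{thm:prog}. Let $q$ and $D$ be as in Lemma~\ref{lem:absorb}, and let $w$ be the block given by Theorem~\ref{thm:res} for $\cP$, $D$ and $q$, taken independent of the $b_j$. All of these are now fixed, and implied constants may depend on them. For large $J$, define $L=\sigma(w)M_J$, $Y_1,\dots,Y_k$ and $R$ as in Theorem~\ref{thm:prog}. Note that $D\mid L$ and $0.99L\le Y_i\le L$.

\begin{claim}\label{cl:local}
There is a multiple $N_0\in[0.99kL,kL]$ of $q$ with $R(N_0)\ge c_k/L$.
\end{claim}

\begin{proof}
Write $Y_i=w_iA_i$, where $w_i$ is a copy of $w$ and $A_i$ is a copy of $a_J$. By spreadness, the probability that $\gcd(A_1,A_2)>1$ or $\gcd(A_3,A_4)>1$ is at most $2\sum_{p\in\cP}p^{-2\theta}\le1/2$. Fix values of the $A_i$ for which neither happens, so that every prime fails to divide at least two of them.

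Let $u_1,\dots,u_k$ be independent uniform units modulo $q$, and let $\ell^e$ exactly divide $q$. Every residue modulo $\ell^e$ is a sum of two units in at least $\ell^{e-1}(\ell-2)$ ways. Hence $\ell^e$ divides $\sum_iu_iA_i$ with probability at least $\ell^{-e}(1-(\ell-1)^{-2})$. These events are independent for different $\ell$, and $q$ is odd. Since $\prod_{m\ge2}(1-m^{-2})=1/2$, we find that $q$ divides $\sum_iu_iA_i$ with probability at least $1/(2q)$.

By Theorem~\ref{thm:res}(iii), replacing the $u_i$ by the $w_i$ loses a factor of at most $2^k$. Therefore $\Pr(q\mid\sum_iY_i)\ge2^{-k-2}/q$. There are at most $kL/q$ positive multiples of $q$ up to $kL$, and the claim follows.
\end{proof}

Apply Lemma~\ref{lem:absorb} to this $N_0$, obtaining $g$ and $N$. By Theorem~\ref{thm:prog} and the choice of $K$,
\[
R(N)\ge c_k/(2L).
\]
By~\eqref{eq:atom}, each $Y_i$ takes any given value with probability $O(M_J^{-\theta})$. For $i\ne j$, the probability that $Y_i=Y_j$ and $Y_1+\dots+Y_k=N$ is therefore $O(M_J^{-2\theta})=o(1/L)$, as we see by revealing $Y_j$ and then a third variable last. It follows that there are $\gg M_J^{k\theta-1}$ sets $\{y_1,\dots,y_k\}$ of distinct values of $wa_J$ with sum $N$.

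For each of these, put $n_i=gy_i$. The prime factors of $g$ divide $D$ and lie outside $\cP$, so $g$ is coprime to every $y_i$. Hence
\[
\sigma(n_i)=\sigma(g)L\quad\text{for all }i,\qquad\sum_{i=1}^kn_i=gN=x\,\sigma(g)L,
\]
as required.

Finally, Lemma~\ref{lem:blocks}(iii) and the bound on $g$ give $n_i\le C'M_J^{1.001}$ for some constant $C'$. Given a large $X$, take the largest $J$ with $C'M_J^{1.001}\le X$. By Lemma~\ref{lem:blocks}(ii), $M_J=X^{1/1.001-o(1)}$. Since $(0.702k-1)/1.001>0.7k-1$, we obtain at least $X^{0.7k-1}$ sets.
\end{proof}

\end{document}
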